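# Breaking the 1/2 barrier for the non-vanishing of Dirichlet L-functions of a given modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Generalized Riemann Hypothesis is known to imply that $L(\frac12,\chi)\neq0$ for at least $\frac12-o(1)$ of the primitive characters modulo $q$. This proportion had been exceeded only on average over $q$. Under the same hypothesis we obtain the proportion $\frac12+\frac5{3776}-o(1)$ for every modulus. We also improve the best averaged proportion. Like Grenié and Molteni, we let the test function in the explicit formula overshoot its natural support. We weight the overshoot by the root number, which makes the additional primes tractable.

## 1. Introduction

It is conjectured that $L(\frac12,\chi)\ne0$ for every primitive Dirichlet character $\chi$. Throughout, $q\not\equiv2\pmod 4$, so that primitive characters modulo $q$ exist, and $\varphi^*(q)$ is their number. GRH means the Riemann Hypothesis for all Dirichlet $L$-functions.

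### Previous results

For an individual large modulus, Balasubramanian and Murty [1] obtained the first positive proportion of non-vanishing. The mollifier method has since given the following proportions, each up to $o(1)$.

- For general $q$: $1/3$ (Iwaniec–Sarnak [9]), $0.3411$ (Bui [2]), $7/19$ (Qin–Wu [16]) and $3/8$ (Durkan–Pearce-Crump [5]).
- For prime $q$: $3/8$ (Khan–Ngo [11]) and $5/13$ (Khan–Milićević–Ngo [10]).
- For squarefree $q$: $5/13$, and for certain special moduli $2/5$ (both in [5]).

Under GRH, the one-level density of zeros gives $\frac12-o(1)$. This goes back to Murty [14]; see also Hughes–Rudnick [7]. To our knowledge it has remained the best consequence of GRH for an individual modulus.

With an additional average over $q$, Pratt [15] obtained $0.50073$ unconditionally. Drappeau, Pratt and Radziwiłł [4] obtained $\frac12+\frac{25}{2236}=0.51118\ldots$ under GRH. Both proofs use cancellation in sums of Kloosterman sums that comes from the extra average.

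### New results

Write $\operatorname{ord}(\chi)$ for the order of vanishing of $L(s,\chi)$ at $s=\frac12$.

**Theorem 1.** *Assume GRH. Let $\kappa\in\{0,1\}$, and let $\mathcal F$ be the set of primitive characters modulo $q$ with $\chi(-1)=(-1)^\kappa$. As $q\to\infty$,*
$$\frac1{|\mathcal F|}\sum_{\chi\in\mathcal F}\operatorname{ord}(\chi)\le\frac12-\frac5{3776}+o(1).$$
*In particular, for every sufficiently large $q\not\equiv2\pmod4$, more than $50.13\%$ of the primitive characters modulo $q$ satisfy $L(\frac12,\chi)\ne0$.*

**Theorem 2.** *Assume GRH. For all sufficiently large $Q$, the average of $\operatorname{ord}(\chi)$ over primitive characters of conductor in $[Q,2Q]$ is less than $0.4879$. In particular, more than $51.21\%$ of them satisfy $L(\frac12,\chi)\neq0$.*

A proof of GRH has recently been announced; see Liu [12], who follows work of Alpöge and Sernau. We have not checked it, and we keep GRH as a hypothesis. If it is correct, both theorems are unconditional.

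### The method

The bound $\frac12$ comes from the inequality $\operatorname{ord}(\chi)\le\sum_\gamma|U(\gamma)|^2$. Here $\frac12+i\gamma$ runs over the zeros, $U(t)=\int u(z)q^{itz}dz$ and $U(0)=1$. The average of the right side is known when $u$ is supported in an interval of length $2$, say $(-2,0)$.

Grenié and Molteni [6] broke a similar barrier, the constant $4$ in Bach's bound for generators of class groups. They let the test function extend beyond its natural support and bounded the additional primes crudely. This succeeds because the gain is of first order in the perturbation, while the cost is of second order.

A literal copy of their argument fails here, because a crude bound for the primes $p\equiv\pm1\pmod q$ up to $q^{2+\delta}$ loses a power of $q$. Our test function also overshoots, but the overshoot depends on $\chi$. We replace $U$ by $U+V_\chi$, where $V_\chi(0)=0$, the function $V_\chi$ involves values $z>0$, and it carries the root number and a short Dirichlet polynomial as factors.

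The root number turns the congruence on the additional primes into a Kloosterman fraction. The Dirichlet polynomial supplies a bilinear structure. These primes can then be handled using only $\Lambda(n)\le\log n$ and Weil's bound. Meanwhile $V_\chi$ still correlates with $U$ on the zeros, and this gives the first-order gain.

Root-number twists appear in the mollifier of Michel and VanderKam [13]. Our evaluation of the correlation, by passing from additive to multiplicative characters, is modelled on Conrey, Ghosh and Gonek [3].

## 2. The test function

We assume GRH from now on. Let $Q$ be large and $Q/2\le q\le3Q$. Put
$$\mathcal L=\log Q,\qquad \nu(x)=\frac{\log x}{\mathcal L},\qquad \varrho=\frac{\varphi(q)}q,\qquad c(a)=\frac{\mu(a)a}{\varphi(a)}.$$
Let $\mathbb E$ denote the average over $\chi\in\mathcal F$. The root number is $\omega_\chi=\tau(\chi)/(i^\kappa\sqrt q)$, where $\tau(\chi)$ is the Gauss sum; it has modulus $1$. Sums over $\gamma$ run over the ordinates of the non-trivial zeros of $L(s,\chi)$, with multiplicity. We write $e(x)=e^{2\pi ix}$ and $d(n)$ for the divisor function. In a fraction, $\bar n$ is the inverse of $n$ modulo the denominator.

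Fix $\sigma\in[2,\frac52)$ and put $\theta=\sigma-2$. For Theorem 1 we only need $\sigma=2$ and $Q=q$. Define the bounded convex open set
$$\Omega=\{(\alpha,\beta,z):\ 0<\beta<\alpha-\theta,\quad \alpha+\beta<\tfrac12,\quad 2\alpha-1<z<\alpha-\beta-\theta\}.$$
Fix real functions $u\in C_c^\infty((-\sigma,0))$ and $g\in C_c^\infty(\Omega)$ with
$$\int u(z)\,dz=1,\qquad \int g(\alpha,\beta,z)\,dz=0\quad\text{for all }\alpha,\beta.\tag{1}$$
Choose $\eta\in(0,\frac14)$ so that $\operatorname{supp}u\subset[-\sigma+\eta,0]$ and every inequality defining $\Omega$ holds with margin $\eta$ on $\operatorname{supp}g$.

Implied constants may depend on $\sigma,u,g,\eta$ and on an arbitrarily small $\varepsilon>0$, whose value may change from line to line. All estimates are uniform in $q$ and $\kappa$.

Let $\mathcal P$ be the set of pairs of integers $a,b\in[Q^\eta,Q^{1/2}]$ with $a$ squarefree and $(a,b)=(ab,q)=1$. In sums over such pairs we abbreviate $\alpha=\nu(a)$ and $\beta=\nu(b)$, and likewise for primed variables. Define
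$$U(t)=\int u(z)Q^{itz}\,dz,$$
$$V_\chi(t)=\frac{\omega_\chi}{\varrho\mathcal L}\sum_{(a,b)\in\mathcal P}\frac{c(a)\chi(a)\bar\chi(b)}{\sqrt{ab}}\Big(\frac{aQ}b\Big)^{-it}\int g(\alpha,\beta,z)Q^{itz}\,dz.$$
The pairs that contribute satisfy
$$b\le a,\qquad ab\le Q^{1/2-\eta}.\tag{2}$$
By (1), $U(0)=1$ and $V_\chi(0)=0$. Hence
$$\operatorname{ord}(\chi)\le\sum_\gamma|U(\gamma)+V_\chi(\gamma)|^2.\tag{3}$$
The following three propositions evaluate the average of the right side.

**Proposition A.** *If $\sigma=2$, then $\displaystyle\mathbb E\sum_\gamma|U(\gamma)|^2=\int u^2+o(1)$.*

**Proposition B.** *We have $\displaystyle\mathbb E\sum_\gamma|V_\chi(\gamma)|^2=J(g)+o(1)$, where*
$$J(g)=\iiint g^2+\iint\Big(\int g\,d\alpha\Big)^2d\beta\,dz-\iint\Big(\int g\,d\beta\Big)^2d\alpha\,dz.$$

**Proposition C.** *We have*
$$\mathbb E\sum_\gamma V_\chi(\gamma)\overline{U(\gamma)}=-\iiint g(\alpha,\beta,z)u(z)\,d\alpha\,d\beta\,dz+o(1).$$

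Proposition A is classical. Proposition C is the main step.

## 3. Deduction of the theorems

Put
$$M(u,g)=\int u^2-2\iiint gu+J(g),\qquad r=1-2\theta.$$
We first show that, over the pairs $(u,g)$ allowed in Section 2,
$$\inf M(u,g)\le\frac1\sigma-\frac{15r^3}{16\sigma^2(160+17r)}.\tag{4}$$

Let $u_*=\sigma^{-1}\mathbf 1_{(-\sigma,0)}$. Let $g_*$ vanish outside $\Omega$, and on $\Omega$ put
$$g_*(\alpha,\beta,z)=\begin{cases}\alpha-\beta-\theta,&z<0,\\ -(1-2\alpha),&z\ge0.\end{cases}$$
These functions satisfy (1).

Contract $g_*$ slightly towards an interior point of the convex set $\Omega$, and then convolve with a smooth bump function of small support. Both operations preserve the second condition in (1). So $g_*$ is an $L^2$-limit of allowed functions, and clearly so is $u_*$. Since $\Omega$ is bounded, $M$ is continuous in the $L^2$ norms. Thus $\inf M\le M(u_*,\lambda g_*)$ for every real $\lambda$.

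Put $I=\iiint_{z<0}g_*$. Write $J(g_*)=J_0+J_1-J_2$ for the three terms in Proposition B. Then
$$M(u_*,\lambda g_*)=\frac1\sigma-\frac{2\lambda I}\sigma+\lambda^2J(g_*).\tag{5}$$

Suppose first that $\theta=0$. Integration over the triangle $0<\beta<\alpha$, $\alpha+\beta<\frac12$ gives
$$I=\iint(\alpha-\beta)(1-2\alpha)=\frac1{256},\qquad J_0=\iint(\alpha-\beta)(1-2\alpha)(1-\alpha-\beta)=\frac1{384}.$$
Separating $z>0$ from $z<0$, we find
$$\begin{aligned}J_1={}&\int_0^{1/2}\!\!\int_0^{1/4-z/2}(\tfrac12-z)^2(\tfrac12-z-2\beta)^2\,d\beta\,dz\\
&+\int_0^{1/4}\!\!\int_{2\beta-1}^0\tfrac14\Big(\min\big(\tfrac{1+z}2,\tfrac12-\beta\big)-\beta\Big)^4dz\,d\beta=\frac1{2304}+\frac1{5120}.\end{aligned}$$
Similarly, with $m=\min(\alpha,\frac12-\alpha)$,
$$J_2=\int_0^{1/2}(1-2\alpha)^2\big(\alpha m^2-\tfrac23m^3\big)d\alpha+\int_0^{1/2}(1-2\alpha)\big(\alpha m-\tfrac12m^2\big)^2d\alpha=\frac{11}{46080}+\frac7{61440}.$$
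Thus $J_1-J_2=17/61440$.

The map $(\alpha,\beta,z)\mapsto(\theta+r\alpha,r\beta,rz)$ carries the region for $\theta=0$ onto the general region, and multiplies the values of $g_*$ by $r$. So in general
$$I=\frac{r^4}{256},\qquad J(g_*)=\frac{r^5}{384}+\frac{17r^6}{61440}=\frac{r^5(160+17r)}{61440}.$$
The minimum of (5) over $\lambda$ is $1/\sigma-I^2/(\sigma^2J(g_*))$. This proves (4).

**Proof of Theorem 1.** Take $\sigma=2$ and $Q=q$. By (3) and the three propositions, $\limsup\mathbb E\operatorname{ord}(\chi)\le M(u,g)$ for every allowed pair $(u,g)$. The right side of (4) is $\frac12-\frac{15}{64\cdot177}=\frac12-\frac5{3776}$. ∎

**Proof of Theorem 2.** Take $\sigma=2+\frac{50}{1093}$. We use [4, Theorem 1], which states the following. If $\Phi$ is smooth and supported in $[\frac12,3]$, and $\phi$ is a smooth test function with $\operatorname{supp}\hat\phi\subset(-\sigma,\sigma)$, then
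$$\sum_q\Phi\Big(\frac qQ\Big)\sum_{\substack{\chi\bmod q\\ \text{primitive}}}\sum_\gamma\phi\Big(\frac{\gamma\mathcal L}{2\pi}\Big)=\hat\phi(0)\sum_q\Phi\Big(\frac qQ\Big)\varphi^*(q)+o(Q^2).$$
For the Schwartz function $\phi(x)=|\int u(z)e(xz)dz|^2$, this replaces Proposition A. Propositions B and C are uniform in $q$ and $\kappa$, so they can be averaged.

For fixed non-zero $\Phi\ge0$, the $\Phi$-weighted average of $\operatorname{ord}(\chi)$ therefore has upper limit at most the right side of (4). With $r=993/1093$, this is
$$0.488819\ldots-0.000957\ldots<0.48787.$$
Finally, take $\Phi$ to be a sufficiently close majorant of $\mathbf 1_{[1,2]}$, and use $\sum_{Q\le q\le2Q}\varphi^*(q)\gg Q^2$. ∎

## 4. Preliminaries

For $k\in C_c^\infty(\mathbb R)$ put $k^\sharp(t)=\int k(y)Q^{ity}dy$. For $\chi\in\mathcal F$, the explicit formula [8, §5.5] reads
$$\sum_\gamma k^\sharp(\gamma)=\mathcal A(k)-\frac1{\mathcal L}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big(\chi(n)k(\nu(n))+\bar\chi(n)k(-\nu(n))\Big),\tag{6}$$
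where
$$\mathcal A(k)=\frac1{2\pi}\int k^\sharp(t)\Big(\log\frac q\pi+\operatorname{Re}\frac{\Gamma'}\Gamma\Big(\frac14+\frac\kappa2+\frac{it}2\Big)\Big)dt.$$
The term $\mathcal A(k)$ is independent of $\chi\in\mathcal F$. Every $k$ used below satisfies $\|k\|_1+\|k''\|_1\ll1$. Hence $k^\sharp(t)\ll(1+\mathcal L|t|)^{-2}$, and
$$\mathcal A(k)=k(0)+O(1/\mathcal L).$$

Let $\sum^\flat_{vw=q}$ denote a sum over factorizations with $v$ squarefree and $(v,w)=1$.

**Lemma 1.**

(a) *We have $|\mathcal F|=\frac12\varphi^*(q)+O(1)\gg Q^{1-\varepsilon}$ and*
$$\sum\nolimits^\flat_{vw=q}\frac{\mu(v)\varphi(w)}{\varphi(v)}=\frac{\varphi^*(q)}\varrho.$$

(b) *For $1\le Y\le Q^2$,*
$$\sum_{\substack{mm'\le Y\\ m\ne m'}}\frac{|\mathbb E\,\chi(m)\bar\chi(m')|}{\sqrt{mm'}}\ll Q^{\varepsilon-1}\sqrt Y.$$

(c) *For $(mm',q)=1$,*
$$\mathbb E\,\omega_\chi\chi(m)\bar\chi(m')=\frac1{|\mathcal F|\sqrt q}\sum\nolimits^\flat_{vw=q}\varphi(w)\operatorname{Re}\Big(i^{-\kappa}e\Big(\frac{m'\,\overline{mv}}w\Big)\Big).$$

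*Proof.* For $(mm',q)=1$, orthogonality of primitive characters gives
$$\sum_{\chi\in\mathcal F}\chi(m)\bar\chi(m')=\frac12\sum_\pm(\pm1)^\kappa\sum_{w\mid(q,\,m\mp m')}\mu(q/w)\varphi(w).\tag{7}$$

(a) Take $m=m'=1$ to get the formula for $|\mathcal F|$. The other assertions follow by multiplicativity from $\varphi^*(p)=p-2$ and $\varphi^*(p^j)=p^j(1-1/p)^2$ for $j\ge2$.

(b) The right side of (7) is at most $(q,m-m')+(q,m+m')$ in absolute value. By symmetry we may assume $m>m'$. Then $h=m\pm m'$ satisfies $1\le h\le2m$. Since $\sum_{h\le H}(h,q)h^{-1/2}\ll d(q)\sqrt H$, the sum in (b) is
$$\ll Q^{\varepsilon-1}\sum_{m'\le\sqrt Y}\frac{\sqrt Y}{m'}.$$

(c) Open the Gauss sum and apply (7). With $q=vw$ and $(n,w)=1$, we need the sum of $e(x/q)$ over reduced residues $x\bmod q$ with $x\equiv n\pmod w$. If a prime $p$ divides $(v,w)$, the shift $x\mapsto x+q/p$ shows that this sum is zero. Otherwise it equals $\mu(v)e(n\bar v/w)$, by the Chinese remainder theorem. Taking $n\equiv\pm m'\bar m$ gives (c). ∎

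Put
$$\mathfrak m(a,b)=\frac{c(a)^2}{\varrho^2\mathcal L^2ab}.$$

**Lemma 2.** *For a fixed Lipschitz function $F$ on $[\eta,\frac12]^2$,*
$$\sum_{(a,b)\in\mathcal P}\mathfrak m(a,b)F(\alpha,\beta)=\iint_{[\eta,1/2]^2}F+o(1).$$
*In particular, $\sum_{\mathcal P}\mathfrak m(a,b)\ll1$.*

*Proof.* The number of $b\le x$ coprime to $aq$ is $\varrho x\varphi(a)/a+O(d(aq))$. Partial summation in $b$ reduces the left side to
$$\frac1{\varrho\mathcal L}\sum_{Q^\eta\le a\le Q^{1/2}}\frac{f(a)}a\int_\eta^{1/2}F(\nu(a),\beta)\,d\beta+O(Q^{\varepsilon-\eta}),$$
where $f(a)=\mathbf 1_{(a,q)=1}\,\mu^2(a)a/\varphi(a)$.

Write $f=\mathbf 1_{(\cdot,q)=1}*f_1$. The multiplicative function $f_1$ is supported on cube-free integers coprime to $q$, with $f_1(p)=1/(p-1)$ and $f_1(p^2)=-p/(p-1)$. Thus $\sum f_1(n)/n=1$ and $\sum|f_1(n)|n^{-2/3}\ll1$. It follows that
$$\sum_{a\le x}f(a)=\varrho x+O(d(q)x^{2/3}).$$
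Partial summation in $a$ finishes the proof. ∎

**Lemma 3.** *Let $1\le A,B,N,w\le3Q$ and $(h,w)=1$. Let $|\xi_{a,b}|\le1$ be supported on $a\in[A,2A)$, $b\in[B,2B)$ with $(a,bw)=1$. Then*
$$\sum_{\substack{n\le 2N\\(n,w)=1}}\Big|\sum_{a,b}\xi_{a,b}\,e\Big(\frac{hb\,\overline{an}}w\Big)\Big|^2\ll Q^\varepsilon\Big(ABN+(AB)^2\Big(\frac Nw+\sqrt w\Big)\Big).$$

*Proof.* Expand the square and put $\Delta=a'b-ab'$. The sum over $n$ has phase $h\Delta\,\overline{aa'n}/w$.

If $\Delta=0$, then $(a,b)=(a',b')$ as pairs, because both pairs are coprime. These terms give $O(ABN)$.

If $\Delta\ne0$, complete the sum over $n$. The zero frequency gives a Ramanujan sum, and Weil's bound [8, Corollary 11.12] applies to the other frequencies. The sum is therefore $\ll Q^\varepsilon(\Delta,w)(N/w+\sqrt w)$. By the divisor bound, each $\Delta$ arises $O(Q^\varepsilon AB)$ times. Finally, $\sum_{0<|\Delta|\le4AB}(\Delta,w)\ll d(w)AB$. ∎

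**Lemma 4.** *Let $\psi$ be a character of modulus at most $Q^2$, and let $1\le B,T\le Q$. Let $W(y,x)$ be smooth and supported in $[1,B]\times[Q^{-3},Q^3]$, with*
$$(y\partial_y)^j(x\partial_x)^lW\ll T^l\qquad(j,l\in\{0,1\}).$$
*Put*
$$\Sigma(\psi)=\sum_{b,n}\frac{\psi(bn)\Lambda(n)}{\sqrt{bn}}W(b,bn).$$
*If $\psi$ is non-principal, then $\Sigma(\psi)\ll Q^\varepsilon\sqrt T$. If $\psi$ is principal, then*
$$\Sigma(\psi)=\sum_b\frac{\psi(b)}b\int_0^\infty W(b,x)\frac{dx}{\sqrt x}+O(Q^\varepsilon\sqrt{BT}).$$

*Proof.* Let $\widetilde W$ be the Mellin transform in both variables. Then
$$\Sigma(\psi)=\frac{-1}{(2\pi i)^2}\int_{(0)}\int_{(1)}\widetilde W(s_1,s_2)\,L(\tfrac12+s_1+s_2,\psi)\,\frac{L'}L(\tfrac12+s_2,\psi)\,ds_2\,ds_1.$$
Suppose $\psi$ is non-principal. Move the inner contour to $\operatorname{Re}s_2=\varepsilon$; by GRH no pole is crossed. Write $t_j=\operatorname{Im}s_j$. By the standard consequences of GRH [8, §5.7], the product of $L$ and $L'/L$ there is
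$$\ll\big(Q(1+|t_1|)(1+|t_2|)\big)^\varepsilon.$$
The Euler factors at primes dividing the modulus are absorbed in this bound.

Apply Plancherel's theorem to $W(e^Y,e^X)e^{\varepsilon X}$ and to its derivatives $\partial_Y$, $\partial_X$ and $\partial_Y\partial_X$. This gives
$$\iint|\widetilde W(it_1,\varepsilon+it_2)|^2(1+t_1^2)(1+t_2^2/T^2)\,dt_1dt_2\ll Q^{6\varepsilon}\mathcal L^2.$$
The Cauchy–Schwarz inequality now gives $\Sigma(\psi)\ll Q^{O(\varepsilon)}\sqrt T$.

If $\psi$ is principal, fix $b$ and argue in the same way in the second variable only. The pole of $-L'/L$ at $1$ gives the stated main term. The shifted integral gives $O(b^{-1/2}Q^\varepsilon\sqrt T)$. Now sum over $b\le B$. ∎

## 5. Proofs of Propositions A and B

**Proof of Proposition A.** We have $|U|^2=k^\sharp$, where $k(y)=\int u(z)u(z-y)dz$ is supported in $|y|\le2-\eta$. By Lemma 1(b), the prime sum in (6) has average $O(Q^{\varepsilon-\eta/2})$. Also $\mathcal A(k)=\int u^2+o(1)$. ∎

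**Proof of Proposition B.** For $(a,b),(a',b')\in\mathcal P$, put $m=ab'$ and $m'=a'b$. The root number cancels in $|V_\chi|^2$, and
$$|V_\chi(t)|^2=\frac1{\varrho^2\mathcal L^2}\sum_{(a,b),(a',b')\in\mathcal P}\frac{c(a)c(a')}{\sqrt{mm'}}\chi(m)\bar\chi(m')\,k^\sharp(t),$$
where
$$k(y)=\int g(\alpha,\beta,z)\,g\big(\alpha',\beta',z-y-\nu(m/m')\big)\,dz.$$
Apply (6) and average over $\chi$.

*The term $\mathcal A(k)$.* By (2), $mm'\le Q$. Lemma 1(b) and the divisor bound show that the terms with $m\ne m'$ contribute $O(Q^{\varepsilon-1/2})$. If $m=m'$, the two pairs coincide. By Lemma 2 these terms contribute $\iiint g^2+o(1)$.

*The prime sums.* Interchanging the two pairs shows that the two prime sums are complex conjugates. Together they give
$$-\frac2{\varrho^2\mathcal L^3}\operatorname{Re}\sum_{(a,b),(a',b')}\sum_n\frac{c(a)c(a')\Lambda(n)}{\sqrt{mnm'}}\,k(\nu(n))\,\mathbb E\,\chi(mn)\bar\chi(m').\tag{8}$$
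If $k(\nu(n))\neq0$, then $\nu(mn/m')=z-z'$ for some $z<\alpha-\beta$ and $z'>2\alpha'-1$. Hence
$$\nu(mnm')=z-z'+2\alpha'+2\beta<1+\alpha+\beta<\tfrac32.$$
By Lemma 1(b), the terms with $mn\ne m'$ contribute $O(Q^{\varepsilon-1/4})$.

Now suppose $mn=m'$, with $n=p^j$. Then $a'/b'=p^ja/b$. Both $a/b$ and $a'/b'$ are in lowest terms, so
$$a'=ap^{j_1},\qquad b=b'p^{j_2},\qquad j_1+j_2=j,\qquad j_1,j_2\ge0.$$
In particular $p\nmid q$, $(a,b')\in\mathcal P$ and $\sqrt{mnm'}=ab'p^j$. The terms with $j\ge2$ contribute
$$\ll\frac1{\mathcal L}\sum_{(a,b')\in\mathcal P}\mathfrak m(a,b')\sum_p\sum_{j\ge2}\frac{(j+1)\log p}{p^j}\ll\frac1{\mathcal L}.$$

For $j=1$, use $c(ap)=-c(a)p/(p-1)$ for $p\nmid a$, and rename $b'$ as $b$. Up to $o(1)$, the expression (8) becomes
$$\begin{aligned}\frac2{\mathcal L}\sum_{(a,b)\in\mathcal P}\mathfrak m(a,b)\int g(\alpha,\beta,z)\bigg(&\sum_{p\nmid abq}\frac{\log p}{p-1}\,g(\alpha+\nu(p),\beta,z)\\&-\sum_{p\nmid aq}\frac{\log p}p\,g(\alpha,\beta+\nu(p),z)\bigg)dz.\end{aligned}$$
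Since $\sum_{p\mid abq}(\log p)/p\ll\log\mathcal L$, the restrictions on $p$ can be dropped at a cost of $o(1)$. By Mertens' theorem and Lemma 2, the expression tends to
$$2\iiint g(\alpha,\beta,z)\int_0^\infty\big(g(\alpha+x,\beta,z)-g(\alpha,\beta+x,z)\big)\,dx\,d\alpha\,d\beta\,dz.$$
The identity $2\int f(y)\int_0^\infty f(y+x)\,dx\,dy=(\int f)^2$ turns this into the last two terms of $J(g)$. ∎

## 6. Proof of Proposition C

Put
$$R(\alpha,\beta,x)=\int g(\alpha,\beta,z)u(z+x)\,dz,\qquad k_{a,b}(y)=R(\alpha,\beta,\beta-\alpha-1-y).$$
The function $R$ is smooth and compactly supported. By the definition of $\Omega$, on its support we have
$$\beta-\alpha-2+\eta\le x\le1-2\alpha-\eta.\tag{9}$$
For real $t$,
$$V_\chi(t)\overline{U(t)}=\frac{\omega_\chi}{\varrho\mathcal L}\sum_{(a,b)\in\mathcal P}\frac{c(a)\chi(a)\bar\chi(b)}{\sqrt{ab}}\,k_{a,b}^\sharp(t).$$
By (6), the average in Proposition C equals $P_0-P_+-P_-$, where
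$$\begin{aligned}
P_0&=\frac1{\varrho\mathcal L}\sum_{(a,b)\in\mathcal P}\frac{c(a)}{\sqrt{ab}}\,\mathcal A(k_{a,b})\,\mathbb E\,\omega_\chi\chi(a)\bar\chi(b),\\
P_+&=\frac1{\varrho\mathcal L^2}\sum_{(a,b)\in\mathcal P}\ \sum_{(n,q)=1}\frac{c(a)\Lambda(n)}{\sqrt{abn}}\,k_{a,b}(\nu(n))\,\mathbb E\,\omega_\chi\chi(an)\bar\chi(b),\\
P_-&=\frac1{\varrho\mathcal L^2}\sum_{(a,b)\in\mathcal P}\ \sum_{(n,q)=1}\frac{c(a)\Lambda(n)}{\sqrt{abn}}\,k_{a,b}(-\nu(n))\,\mathbb E\,\omega_\chi\chi(a)\bar\chi(bn).
\end{aligned}$$
By Lemma 1(c), each character average is $O(Q^{\varepsilon-1/2})$. So (2) gives $P_0\ll Q^{\varepsilon-1/4}$.

### 6.1. The sum $P_+$

This sum contains the additional primes created by the overshoot. The first inequality in (9) restricts it to $n\le Q^{1-\eta}$. Impose this restriction, and then separate $n$ from $(a,b)$ by writing
$$k_{a,b}(\nu(n))=\int\hat k_{a,b}(\xi)\,e(\xi\nu(n))\,d\xi,\qquad \hat k_{a,b}(\xi)\ll(1+|\xi|)^{-2}.$$

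Lemma 1(c) produces the phases $e(\pm\bar v\,b\,\overline{an}/w)$, with weights
$$\frac{\varphi(w)}{|\mathcal F|\sqrt q}\ll\frac{Q^\varepsilon}{v\sqrt q}.$$
Split $a,b,n$ into dyadic ranges of sizes $A,B,N$. Apply Cauchy–Schwarz in $n$, use $\Lambda(n)\le\mathcal L$, and apply Lemma 3 with $h=\pm\bar v$. Each range and each factorization $q=vw$ contributes
$$\ll\frac{Q^\varepsilon\sqrt N}{v\sqrt{qABN}}\Big(ABN+(AB)^2\Big(\frac Nw+\sqrt w\Big)\Big)^{1/2}\ll Q^\varepsilon\Big(\frac Nq+\frac{AB}{\sqrt q}\Big)^{1/2}.$$
The last step uses $N/(v^2w)\le N/q\ll1$. Since $N\le Q^{1-\eta}$ and $AB\le Q^{1/2-\eta}$, we conclude that
$$P_+\ll Q^{\varepsilon-\eta/2}.$$

### 6.2. The sum $P_-$

Since $(av,w)=1$, reciprocity gives
$$e\Big(\frac{bn\,\overline{av}}w\Big)=e\Big(-\frac{bn\bar w}{av}\Big)\,e\Big(\frac{bn}{aq}\Big).$$
Define
$$W_a(y,x)=R\Big(\nu(a),\nu(y),\nu\Big(\frac x{aQ}\Big)\Big)\,e\Big(\frac x{aq}\Big).$$
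By Lemma 1(c),
$$P_-=\frac1{\varrho\mathcal L^2|\mathcal F|\sqrt q}\sum\nolimits^\flat_{vw=q}\varphi(w)\sum_{\substack{Q^\eta\le a\le Q^{1/2-\eta}\\(a,q)=1}}\frac{c(a)}{\sqrt a}\operatorname{Re}\big(i^{-\kappa}S(a,v)\big),\tag{10}$$
where
$$S(a,v)=\sum_{(b,aq)=1}\ \sum_{(n,q)=1}\frac{\Lambda(n)}{\sqrt{bn}}\,e\Big(-\frac{bn\bar w}{av}\Big)W_a(b,bn).$$

Put $T=Q^{1-\eta}/a^2$, so that $1\le T\le Q$. The second inequality in (9) shows that $x/(aq)\ll T$ on the support of $W_a$. Thus $W_a$ satisfies the hypotheses of Lemma 4 with this $T$ and with $B=a$.

In the terms of $S(a,v)$ with $(n,a)>1$, the integer $n$ is a power of a prime dividing $a$. By (2), these terms contribute
$$\ll Q^\varepsilon\sum_{b\le\sqrt Q/a}b^{-1/2}\ll Q^{1/4+\varepsilon}a^{-1/2}.$$

In the remaining terms $(bn,aq)=1$, and we may write
$$e\Big(-\frac{bn\bar w}{av}\Big)=\frac1{\varphi(av)}\sum_{\psi\bmod av}\tau(\bar\psi)\,\psi(-\bar w)\,\psi(bn).$$
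Here $|\tau(\bar\psi)|\le\sqrt{av}$, and the principal character has Gauss sum $\mu(av)$. Apply Lemma 4 to the character modulo $aq$ induced by each $\psi$. Since $avT=vQ^{1-\eta}/a$, we obtain
$$S(a,v)=\frac{\mu(av)}{\varphi(av)}\sum_{(b,aq)=1}\frac1b\int_0^\infty W_a(b,x)\frac{dx}{\sqrt x}+O\bigg(Q^\varepsilon\Big(\frac{vQ^{1-\eta}}a\Big)^{1/2}\bigg).\tag{11}$$
The contribution of this error term to (10) is
$$\ll Q^{\varepsilon-\eta/2}\sum_{v\mid q}v^{-1/2}\sum_{a\le Q}a^{-1}\ll Q^{2\varepsilon-\eta/2}.$$

It remains to evaluate the main term. The substitution $x=aq\xi$ gives
$$\int_0^\infty W_a(b,x)\frac{dx}{\sqrt x}=\sqrt{aq}\int_0^\infty R\big(\alpha,\beta,\nu(\xi q/Q)\big)\,e(\xi)\frac{d\xi}{\sqrt\xi}.$$
Let $D(\xi)=R(\alpha,\beta,\nu(\xi q/Q))-R(\alpha,\beta,0)$. Then
$$D(\xi)\ll\frac{1+|\log\xi|}{\mathcal L},\qquad D'(\xi)\ll\frac1{\xi\mathcal L}.$$
Estimating trivially on $(0,1)$ and integrating by parts on $(1,\infty)$ gives $\int_0^\infty D(\xi)e(\xi)\xi^{-1/2}d\xi\ll1/\mathcal L$. Also $\int_0^\infty e(\xi)\xi^{-1/2}d\xi=(1+i)/2$. Therefore
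$$\int_0^\infty W_a(b,x)\frac{dx}{\sqrt x}=\sqrt{aq}\,\Big(\frac{1+i}2R(\alpha,\beta,0)+O(1/\mathcal L)\Big).\tag{12}$$
This quantity does not depend on $v$.

For both parities, $\operatorname{Re}(i^{-\kappa}(1+i)/2)=\frac12$. Moreover $c(a)\mu(a)/\varphi(a)=c(a)^2/a$. Inserting (11) and (12) in (10) gives
$$P_-=\frac\varrho{|\mathcal F|}\bigg(\sum\nolimits^\flat_{vw=q}\frac{\mu(v)\varphi(w)}{\varphi(v)}\bigg)\sum_{(a,b)\in\mathcal P}\mathfrak m(a,b)\Big(\tfrac12R(\alpha,\beta,0)+O(1/\mathcal L)\Big)+o(1).$$
By Lemma 1(a), the factor in front of the sum over $\mathcal P$ is $2+o(1)$. Lemma 2 now gives
$$P_-=\iint R(\alpha,\beta,0)\,d\alpha\,d\beta+o(1)=\iiint g(\alpha,\beta,z)u(z)\,d\alpha\,d\beta\,dz+o(1).$$
Together with the bounds for $P_0$ and $P_+$, this proves Proposition C. The proofs of Theorems 1 and 2 are complete. ∎
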